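\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\mBY}{\mathfrak m_{BY}}
\newcommand{\mADM}{\mathfrak m_{ADM}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\def\p{\partial}
\def\e{\epsilon}
\def\a{\alpha}

\begin{document}

\title{Quantitative stability of Brown-York mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a compact three manifold with nonnegative scalar curvature and small Brown-York mass $m$ is close to the convex body determined by its boundary metric, once a region with boundary area $O(m^2)$ is removed. The Gaussian curvature and the mean curvature of the boundary are only required to be nonnegative. The errors are $O(m^\a)$ for every $\a<1/3$, and $O(m^{1/2})$ for uniformly convex boundaries. The numbers $1/3$ and $1/2$ cannot be increased.
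\end{abstract}

\maketitle

\section{Introduction}

Let $(\Omega,g)$ be a compact, connected, orientable three manifold with smooth boundary, and let $\Sigma$ be a component of $\p\Omega$ with induced metric $\gamma$. Throughout the paper we assume:
\begin{enumerate}
\item[(a)] the mean curvature $H$ of $\p\Omega$ is nonnegative;
\item[(b)] the Gaussian curvature $K$ of $\Sigma$ is nonnegative and not identically zero;
\item[(c)] the scalar curvature $R$ of $g$ is nonnegative.
\end{enumerate}
Our convention is that the boundary of the Euclidean unit ball has $H=2$. By \cite{GL,HZ,Pog} there is a $C^{1,1}$ isometric embedding $X$ of $(\Sigma,\gamma)$ onto the boundary of a convex body $\Omega_0\subset(\R^3,g_E)$, unique up to congruence. If $H_0$ is its mean curvature, the Brown-York mass \cite{BY} is
$$
\mBY(\Sigma;\Omega,g)=\frac1{8\pi}\int_\Sigma(H_0-H)\,d\sigma .
$$
Shi and Tam proved the following, in \cite{ST02} when $K$ and $H$ are positive and in \cite{ST19} in general.

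\begin{thm}[Shi-Tam]\label{t-ST}
We have $\mBY(\Sigma;\Omega,g)\ge0$. If the mass vanishes, then $(\Omega,g)$ is a domain in $\R^3$.
\end{thm}

The corresponding stability problem is: {\it if the Brown-York mass is small, must $(\Omega,g)$ be close to $\Omega_0$?} A large region can be hidden behind a small Schwarzschild neck, so in general something has to be discarded. For the ADM mass, Huisken and Ilmanen \cite{HI} conjectured that it is enough to discard a region of small boundary area. This was proved by Dong and Song \cite{DS}, and was recently extended to all dimensions by Wang and Zhang \cite{WZ}; see \cite{Sor} for a survey. For the Brown-York mass the problem was taken up by Alaee, Cabrera Pacheco and McCormick \cite{ACM}, who obtained stability in the flat distance for a class of graphs in Euclidean space. As far as we know, the general case has remained open, even for a fixed boundary metric.

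In this paper we solve the problem under (a)--(c), with no further bound on any curvature. For a region $Z\subset\Omega$, we write $\p Z$ for the union of $Z\cap\Sigma$ and the relative boundary of $Z$ in $\Omega$, and $|\p Z|$ for its area. Let $B_r$ be the ball of radius $r$ about the origin of $\R^3$.

\begin{thm}\label{t-main}
Given $\Lambda\ge1$ and $0<\a<1/3$, there are $C,m_0>0$ with the following property. Suppose that {\rm(a)--(c)} hold, that $B_{1/\Lambda}\subset\Omega_0\subset B_1$, and that
$$
\mBY(\Sigma;\Omega,g)<m\le m_0 .
$$
Then there are a compact region $Z\subset\Omega$ with piecewise smooth boundary, containing $\p\Omega\setminus\Sigma$, and a smooth embedding $\Phi:\Omega\setminus Z\to\R^3$ such that:
\begin{enumerate}
\item[(i)] \underline{Excision}: $|\p Z|\le Cm^2$.
\item[(ii)] \underline{Metric}: $\frac12g\le\Phi^*g_E\le2g$ and $\|\Phi^*g_E-g\|_{L^6(\Omega\setminus Z)}\le Cm^{1/2}$.
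\item[(iii)] \underline{Shape}:
$$
\Vol\big(\Phi(\Omega\setminus Z)\,\triangle\,\Omega_0\big)+\int_{\Sigma\setminus Z}\min\{|\Phi-X|,1\}\,d\sigma\le Cm^\a .
$$
\item[(iv)] \underline{Mean curvature}: for every $\varphi\in C^2(\R^3)$,
$$
\Big|\int_\Sigma(H-H_0)\,\varphi\circ X\,d\sigma\Big|\le Cm^\a\|\varphi\|_{C^2}.
$$
\end{enumerate}
If the principal curvatures of $\p\Omega_0$ are at least $1/\Lambda$, the same is true with $\a=1/2$.
\end{thm}

The theorem is false for $\a>1/3$, its last statement is false for $\a>1/2$, and the power in (i) is optimal; see Section \ref{s-sharp}. Since the constants do not involve the regularity of $\Sigma$, the limit in the next result can be any convex body, for example a polyhedron.

\begin{thm}\label{t-conv}
Let $(\Omega_i,g_i)$ and $\Sigma_i$ satisfy {\rm(a)--(c)}, with $\mBY(\Sigma_i;\Omega_i,g_i)\to0$. Suppose that the associated convex bodies converge in the Hausdorff distance to a convex body $P$ with nonempty interior. Then there are regions $Z_i\subset\Omega_i$ with $|\p Z_i|\to0$ such that the closures of $\Omega_i\setminus Z_i$, with their induced length metrics, converge to $P$ in the measured Gromov-Hausdorff sense and in the intrinsic flat sense.
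\end{thm}

Our plan resembles the proof of rigidity in \cite{ST19}. For degenerate boundary data one cannot expect to control a quasi-spherical extension pointwise. Shi and Tam perturb the data conformally until they are positive, attach an extension of small ADM mass, and bound that mass from below by a quantity inside $\Omega$ which survives the perturbation. No limit of the extensions is ever taken. Their quantity is a Hawking mass. We use instead the integral of Bray, Kazaras, Khuri and Stern \cite{BKKS}, together with the excision argument of \cite{DS}.

This shows that the union of $\Omega$ and its extension is close to $\R^3$, but it does not tell which part of $\R^3$ is occupied by $\Omega$. The main work is to prove that the extension is close to $\R^3\setminus\Omega_0$. Since $H$ may be arbitrarily small, the first leaves of the extension could a priori sweep out a large volume. Moreover, the monotonicity formula of \cite{ST02} gives no information where $K=0$. We replace the parallel surfaces of $\p\Omega_0$ by a foliation which becomes strictly convex at a definite rate. This controls the extension outside a layer of width $m^{1/3}$, and the layer is handled by an entropy inequality for the lapse. The rigidity estimate of Friesecke, James and M\"uller \cite{FJM} then locates $\Omega$.

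We do not know whether Theorem \ref{t-main} holds with $\a=1/3$.

Section \ref{s-ext} contains the construction of the extension and the proof of Theorem \ref{t-main} (iv). The other assertions are proved in Section \ref{s-stab}, and the examples are in Section \ref{s-sharp}.

\section{Extension}\label{s-ext}

Assume the hypotheses of Theorem \ref{t-main}. It is enough to treat $\a>1/6$. Set
$$
\delta=m^\a,\qquad \eta=m^{1/3},\qquad p=\frac1{3\a}.
$$
In the {\it uniformly convex case}, meaning the last statement of the theorem, set instead $\delta=m^{1/2}$, $\eta=0$ and $p=2$. In both cases $1<p\le2$, $m\le\delta^p$ and $\eta,m^{1/2}\le\delta$. The letters $C,c$ denote positive constants depending only on $\Lambda$ and $\a$, and $m_0$ is decreased whenever necessary.

Consider a metric $N^2dt^2+\gamma_t$ on the product of $\Sigma$ with an interval. The leaf $\Sigma_t$ has second fundamental form $A=\p_t\gamma_t/2N$ and mean curvature $H=h/N$, where $h=\frac12\tr_{\gamma_t}\p_t\gamma_t$. In this section $K,\nabla,\Delta,d\sigma$ refer to the leaves. By the Gauss equation and the variation formula for $H$, the metric is scalar flat if and only if
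\begin{equation}\label{e-flux}
\p_t(H\,d\sigma)=\big(-\Delta N+N(K+\det A)\big)\,d\sigma .
\end{equation}
Equivalently,
\begin{equation}\label{e-QS}
h\,\p_tN=N^2(\Delta N-KN)+\big(\p_th+h^2-\det\nolimits_{\gamma_t}(\tfrac12\p_t\gamma_t)\big)N .
\end{equation}
This is the quasi-spherical equation of Bartnik \cite{Bar}, in the generality used in \cite{EMW,SWW}. It is parabolic if $h>0$. On a compact interval there are arbitrarily small positive subsolutions depending only on $t$. Hence a solution with smooth positive initial value exists as long as it is bounded from above.

We first make the boundary data positive. The conformal factors in the next lemma are adapted from \cite{ST19}; the collar allows us to keep $R\ge0$.

\begin{lem}\label{l-collar}
For small $\e>0$ there are a metric $g_\e$ on $\Omega$ and a scalar flat metric $N^2dt^2+\gamma_t$ on $\Sigma\times[-1,0]$ such that:
\begin{enumerate}
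\item[(i)] $g_\e$ has $R\ge0$, $\p\Omega$ has positive mean curvature in $g_\e$, and $g_\e\to g$ smoothly as $\e\to0$.
\item[(ii)] The metric and the mean curvature of $\Sigma_{-1}$ are those of $\Sigma$ in $g_\e$.
\item[(iii)] The $\gamma_t$ are conformal to $\gamma$, increase with $t$, and tend smoothly to $\gamma$ as $\e\to0$. The metric $\gamma_0$ has positive Gaussian curvature.
\item[(iv)] $N\le A_0\sqrt{\e/(1+t)}$, with $A_0$ independent of $\e$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\int_\Sigma H_0\,d\sigma\ge8\pi/\Lambda$ and $m$ is small, $H$ is positive somewhere on $\Sigma$. Take a smooth nonzero $\phi\ge0$ on $\p\Omega$ with support in $\Sigma\cap\{H>0\}$. Let $w$ be harmonic with boundary value $1-\e\phi$, and let $g_\e=w^4g$. The new mean curvature is $w^{-2}(H+4w^{-1}\p_\nu w)$. It is positive where $\phi=0$ by the Hopf lemma, and on the support of $\phi$ if $\e$ is small. This gives (i).

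Since $\{K=0\}\ne\Sigma$, there is $\phi_1>0$ on $\Sigma$ with $\Delta_\gamma\phi_1<0$ on $\{K=0\}$. If $K>0$ we take $\phi_1=1$. Put
$$
\gamma_t=w_t^4\gamma,\qquad w_t=1+\e\big((1+t)\phi_1+t\phi\big).
$$
The Gaussian curvature of $\gamma_t$ is $w_t^{-4}(K_\gamma-2\Delta_\gamma\log w_t)$, so (iii) holds. Here $h=4\e(\phi_1+\phi)/w_t$, and the last coefficient in \eqref{e-QS} is $h^2/2$. We solve \eqref{e-QS} with the initial value dictated by (ii).

By (b), the first eigenvalue of $-\Delta_\gamma+K_\gamma$ is positive. Let $\psi>0$ be an eigenfunction for it and let $\bar N=a\sqrt{\e/(1+t)}\,\psi$. For small $\e$, the left side of \eqref{e-QS} for $\bar N$ is at least $-a_1\e\bar N/(1+t)$. The right side is at most $(-a_2a^2\e/(1+t)+a_3\e^2)\bar N$. The constants $a_j>0$ are independent of $\e$ and $a$. So $\bar N$ is a supersolution for large $a$, and it is infinite at $t=-1$. This proves (iv), and existence up to $t=0$.
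\end{proof}

Let $X_\e$ be the smooth Weyl embedding of $\gamma_0$ and let $P_0$ be the body it bounds. By the convergence and uniqueness theorems for convex surfaces \cite{Pog}, we may assume that $X_\e\to X$ uniformly. In particular $B_{1/(2\Lambda)}\subset P_0\subset B_2$, and the mean curvature measure of $P_0$ converges weakly to that of $\Omega_0$ \cite[Section 4.2]{Sch}. In the uniformly convex case $P_0=(1+\e)^2\Omega_0$.

Let $\varphi\in C^2(\R^3)$ and $\varphi_\e=\varphi\circ X_\e$. In the collar, \eqref{e-flux} gives
$$
\frac d{dt}\int_{\Sigma_t}H\varphi_\e\,d\sigma=\int_{\Sigma_t}\Big(-N\Delta\varphi_\e+\big(KN+\tfrac14hH\big)\varphi_\e\Big)d\sigma .
$$
Taking $\varphi=1$ shows that $\int_{\Sigma_t}H\,d\sigma$ is bounded independently of $\e$. The integral $\int|\Delta\varphi_\e|\,d\sigma$ is conformally invariant, and computing it on $\p P_0$ shows that it is at most $C\|\varphi\|_{C^2}$. By Lemma \ref{l-collar} (iv), we conclude that
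\begin{equation}\label{e-limit}
\lim_{\e\to0}\int_{\Sigma_0}(H-H_0)\varphi_\e\,d\sigma=\int_\Sigma(H-H_0)\,\varphi\circ X\,d\sigma,
\end{equation}
where $H_0$ on the left is the mean curvature of $\p P_0$. From now on $\e$ is so small that
\begin{equation}\label{e-eps}
\int_{\Sigma_0}(H_0-H)\,d\sigma<8\pi m,\qquad |g_\e-g|_g\le m,\qquad |X_\e-X|\le m,
\end{equation}
and the collar has volume at most $m$. No constant below depends on $\e$.

\begin{lem}\label{l-foliation}
The exterior of $P_0$ has a smooth foliation by the boundaries of convex bodies $P_t$, $t\ge0$, with positive Gaussian curvature and normal speed $f>0$, such that $f=1$ for $t\ge2$. For $0<t\le1$ we have $P_t\subset B_4$, $\frac12\le f\le1$ and $|Df|\le C$, and the principal curvatures of $\p P_t$ lie in $[ct,C/t]$. In the uniformly convex case they lie in $[c,C/t]$.
\end{lem}

Here and below $D$ is the Euclidean derivative.

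\begin{proof}
Let $d=\dist(\cdot,P_0)$ and $\omega=1-|x|^2/100$. For $0\le t\le2$ let $L_t=\{d\le t\omega\}\subset B_4$. The function $d-t\omega$ is convex. Along $\p L_t$ its gradient is $W=Dd+tx/50$, and $1\le|W|\le1.2$ because $x\cdot Dd\ge0$. The speed of $\p L_t$ is $f=\omega/|W|$, and its second fundamental form is the restriction of
$$
|W|^{-1}\Big(D^2d+\frac t{50}\,g_E\Big).
$$
Since $0\le D^2d\le d^{-1}g_E$, the curvature bounds follow. In the uniformly convex case we also use that $D^2d\ge c$ on $(Dd)^\perp$, which makes a small angle with $W^\perp$. As $D^2d(Dd,\cdot)=0$, we have $|D^2d(W,\cdot)|\le Ct/d\le C$. Together with $|Dt|=1/f$ this gives $|Df|\le C$.

Finally, choose a smooth function $\theta$ with $0\le\theta'\le1$, equal to $t$ on $[0,1]$ and constant on $[2,\infty)$. Let $P_t$ be the parallel body of $L_{\theta(t)}$ at distance $t-\theta(t)$. Its speed is a convex combination of $\omega/|W|$ and $1$.
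\end{proof}

Following the normal trajectories, write $g_E=f^2dt^2+\gamma_t$ outside $P_0$, and let $H_0$ be the Euclidean mean curvature of the leaves. The metrics $\gamma_t$ increase with $t$. We solve \eqref{e-QS} for $t\ge0$, with $H$ continuous at $t=0$. Since $K>0$, the solution is bounded above on bounded intervals, so it exists for all $t$. We obtain a piecewise smooth metric $\tilde g$ on
$$
M=\Omega\cup\big(\Sigma\times[-1,\infty)\big),
$$
equal to $g_\e$ on $\Omega$. The mean curvatures agree from both sides at the corners $t=-1$ and $t=0$. For $t\ge2$ this is the extension of \cite{ST02}. By Theorem 2.1 there, $\tilde g$ is asymptotically flat and
\begin{equation}\label{e-ADM}
8\pi\,\mADM(\tilde g)=\lim_{t\to\infty}\int_{\Sigma_t}(H_0-H)\,d\sigma .
\end{equation}

For $t\ge0$ we identify $\Sigma_t$ with $\p P_t$ and put
$$
u=\frac Nf,\qquad e=u+\frac1u-2=\frac{(u-1)^2}u .
$$
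Then $H=H_0/u$ and $\det A=K/u^2$. If $dV=f\,d\sigma\,dt$ is the Euclidean volume element, that of $\tilde g$ is $u\,dV$. Note that $u\le2e$ where $u\ge4$.

Equation \eqref{e-flux} holds for both $\tilde g$ and $g_E$. Subtracting, and using $\Delta\varphi=\tr_{\Sigma_t}D^2\varphi-H_0\p_\nu\varphi$ with $\nu$ the Euclidean unit normal, we get for $\varphi\in C^2(\R^3)$
\begin{equation}\label{e-test}
\begin{split}
\frac d{dt}&\int_{\Sigma_t}(H-H_0)\varphi\,d\sigma\\
&=\int_{\Sigma_t}\Big((K\varphi+H_0\p_\nu\varphi)\,e-(u-1)\tr_{\Sigma_t}D^2\varphi\Big)f\,d\sigma .
\end{split}
\end{equation}
For $\varphi=1$ this is the monotonicity formula of \cite{ST02,EMW}.

We recall two facts. A complete asymptotically flat three manifold has an {\it exterior region} $M'$, which lies outside all closed minimal surfaces and is bounded by finitely many minimal spheres \cite[Lemma 4.1]{HI}. Let $\Phi^1,\Phi^2,\Phi^3$ be the harmonic functions on $M'$ with zero Neumann data which are asymptotic to the coordinate functions. Then by \cite[Theorem 1.1]{BKKS}, for each $j$,
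\begin{equation}\label{e-BKKS}
\int_{M'}\Big(\frac{|\nabla^2\Phi^j|^2}{|\nabla\Phi^j|}+R|\nabla\Phi^j|\Big)\le16\pi\,\mADM .
\end{equation}

\begin{lem}\label{l-mass}
There is a smooth asymptotically flat metric $\hat g$ on $M$ with $R\ge0$, $|\hat g-\tilde g|_{\tilde g}\le m$ and $\mADM(\hat g)<m$, which has an exterior region $M'\subset M$. Moreover,
\begin{equation}\label{e-deficit}
\int_{\{t\ge0\}}Ke\,dV\le8\pi m,\qquad \int_{\Sigma_t}H\,d\sigma\le\int_{\Sigma_t}H_0\,d\sigma\quad(t\ge0).
\end{equation}
\end{lem}

\begin{proof}
By \eqref{e-eps}, \eqref{e-ADM} and \eqref{e-test}, $\mADM(\tilde g)<m$. Miao's smoothing of corners, followed by his conformal correction \cite{Miao}, gives smooth metrics with $R\ge0$ which converge uniformly to $\tilde g$ and whose masses converge to $\mADM(\tilde g)$. If $\Sigma'=\p\Omega\setminus\Sigma$ is not empty, we impose the Neumann condition on the conformal factor there, so that $\Sigma'$ keeps positive mean curvature. Then $\Sigma'$ is a barrier and is enclosed by a closed minimal surface. If we fill in $\Sigma'$ arbitrarily, the exterior region therefore lies in $M\setminus\Sigma'$.

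By \eqref{e-BKKS} the approximating masses are nonnegative, hence $\mADM(\tilde g)\ge0$. Now \eqref{e-deficit} follows from \eqref{e-ADM} and \eqref{e-test} with $\varphi=1$.
\end{proof}

The weight $K$ in \eqref{e-deficit} may degenerate as $t\to0$. The next lemma makes up for this, and is the main estimate of the paper. It is vacuous in the uniformly convex case.

\begin{lem}\label{l-layer}
We have $\displaystyle\int_0^\eta\int_{\Sigma_t}(1+H_0)N\,d\sigma\,dt\le C\delta$.
\end{lem}

\begin{proof}
{\bf Step 1}: {\it An inequality on the leaves.} Let $0<t\le1$. Radial projection makes $\Sigma_t$ uniformly bi-Lipschitz to the unit sphere. Also $x\cdot\nu\ge c$ and $\int_{\Sigma_t}(1+H_0)\,d\sigma\le C$. From $\Delta(|x|^2/2)=2-H_0\,x\cdot\nu$ we get
$$
\int_{\Sigma_t}H_0\psi\,d\sigma\le C\int_{\Sigma_t}(\psi+|\nabla\psi|)\,d\sigma\qquad\text{for }\psi\ge0 .
$$
Let $z\ge0$ be a Lipschitz function with mean value $\bar z$. Taking $\psi=z^{4/3}$ and using the Poincar\'e inequality,
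$$
\int_{\Sigma_t}(1+H_0)z^{4/3}d\sigma\le C\big(\bar z+\|\nabla z\|_2\big)^{4/3}.
$$
We have $\int K\,d\sigma=4\pi$ and $0<K\le Ct^{-2}$. So for any $1<q<\infty$, the H\"older and Sobolev inequalities give
$$
4\pi\bar z\le\int_{\Sigma_t}Kz\,d\sigma+Ct^{-2/q}\|z-\bar z\|_q\le\int_{\Sigma_t}Kz\,d\sigma+C_q\,t^{-2/q}\|\nabla z\|_2 .
$$
Let $\beta=(1-3\a)/2\in(0,1/4)$. Choosing $q$ large and using Jensen's inequality, we obtain
\begin{equation}\label{e-leaf}
\int_{\Sigma_t}(1+H_0)z^{4/3}d\sigma\le C\int_{\Sigma_t}Kz^{4/3}d\sigma+Ct^{-\beta}\|\nabla z\|_2^{4/3}.
\end{equation}

{\bf Step 2}: {\it An entropy inequality.} For a constant $\lambda\ge4$ put
$$
\zeta=\big(1-\sqrt{\lambda/N}\big)_+,\qquad z=\big(N^{3/4}-\lambda^{3/4}\big)_+,
$$
$$
S(t)=\int_{\Sigma_t}fH_0\,\zeta^2d\sigma=\int_{\Sigma_t}\big(\sqrt{fH_0}-\sqrt{\lambda H}\big)_+^2\,d\sigma .
$$
The last integrand is a $C^1$ function of $(fH_0,H)$, homogeneous of degree one. Hence
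$$
S'=\int_{\Sigma_t}\zeta\,\p_t(fH_0\,d\sigma)-\int_{\Sigma_t}\big(\sqrt{\lambda N}-\lambda\big)_+\p_t(H\,d\sigma).
$$
Write $J=\sqrt\lambda\int_{\Sigma_t\cap\{N>\lambda\}}N^{-1/2}|\nabla N|^2d\sigma=\frac{16}9\sqrt\lambda\,\|\nabla z\|_2^2$. By \eqref{e-flux} and $K+\det A>0$, the second integral is at least $J/2$. For the first we use
$$
\p_t(fH_0\,d\sigma)=(H_0\,\p_tf-f\Delta f+2Kf^2)\,d\sigma .
$$
After an integration by parts, Lemma \ref{l-foliation} bounds it by $C+C\int|\nabla\zeta|\,d\sigma$. On $\{N>\lambda\}$ we have $|\nabla\zeta|=\frac12\sqrt\lambda N^{-3/2}|\nabla N|$, so this is at most $C+J/4$. Therefore
\begin{equation}\label{e-entropy}
S'(t)+\tfrac49\sqrt\lambda\,\|\nabla z\|_2^2\le C\qquad(0<t\le1),
\end{equation}
with $C$ independent of $\lambda$.

{\bf Step 3}: {\it Summation over scales.} Let $\eta^2\le\tau\le\eta$ and $\lambda=4\eta/\tau$. By \eqref{e-deficit} there is $t_0\in[\tau/2,\tau]$ with $\int_{\Sigma_{t_0}}Ke\,d\sigma\le Cm/\tau$. On this leaf $K\ge c\tau H_0$, and $e\ge\lambda/2$ wherever $N>\lambda$. Since $m=\eta^3$,
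$$
S(t_0)\le\int_{\Sigma_{t_0}\cap\{N>\lambda\}}H_0\,d\sigma\le\frac{Cm}{\lambda\tau^2}\le\frac{C\eta^2}\tau .
$$
When $\tau=\eta^2$ we take $t_0=0$ instead. The bound $S(t_0)\le C\eta^2/\tau$ still holds, because $S\le C$. Let $I=[t_0,2\tau]$. As $\tau\le\eta^2/\tau=\lambda^2\tau/16$, integrating \eqref{e-entropy} gives
$$
\int_I\|\nabla z\|_2^2\,dt\le C\lambda^{3/2}\tau .
$$
Now $N\le C(\lambda+z^{4/3})$ and $z^{4/3}\le2e$. By \eqref{e-leaf}, \eqref{e-deficit} and H\"older's inequality,
\begin{align*}
\int_I\int_{\Sigma_t}(1+H_0)N\,d\sigma\,dt
&\le C\lambda\tau+Cm+C\Big(\int_0^{2\tau}t^{-3\beta}dt\Big)^{\frac13}\big(\lambda^{3/2}\tau\big)^{\frac23}\\
&\le C\eta\,\tau^{-\beta}.
\end{align*}
The intervals $I$ belonging to $\tau=2^k\eta^2\le\eta$, $k=0,1,\dots$, cover $[0,\eta]$. Adding the estimates we get $C\eta^{1-2\beta}=C\delta$.
\end{proof}

\begin{lem}\label{l-bulk}
On the Euclidean domain $E=\{\eta<t<1\}$,
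$$
\int_E\Big((1+H_0)e+\min\{|u-1|,1\}^p\Big)dV\le C\delta^p,\qquad\int_E|u-1|\,dV\le C\delta .
$$
\end{lem}

\begin{proof}
We have $|u-1|\le2\sqrt e+2e$ and $\min\{|u-1|,1\}^2\le2e$. In the uniformly convex case $K\ge c(1+H_0)$, and the lemma follows from \eqref{e-deficit}. In the general case $K\ge ct^2(1+H_0)$. Hence $\int_E(1+H_0)e\,dV\le Cm/\eta^2=C\eta$, and
$$
\int_E\sqrt e\,dV\le\Big(\int_EKe\,dV\Big)^{\frac12}\Big(\int_E\frac{dV}K\Big)^{\frac12}\le C\sqrt{m/\eta}=C\eta .
$$
So $\int_E|u-1|\,dV\le C\eta$. Since $\eta=\delta^p$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main} (iv)]
Multiplying $\varphi$ by a cutoff function equal to $1$ on $P_0$, with $C^2$ norm at most $C$, we may assume that $\varphi=0$ on $\Sigma_1$. Integrating \eqref{e-test} over $[0,1]$,
$$
\Big|\int_{\Sigma_0}(H-H_0)\varphi\,d\sigma\Big|\le C\|\varphi\|_{C^2}\int_{\{0\le t\le1\}}\big(Ke+H_0e+|u-1|\big)dV .
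$$
The term $Ke$ is controlled by \eqref{e-deficit}. For the other terms we use Lemma \ref{l-bulk} on $E$. On $\{t\le\eta\}$ we use $H_0e+|u-1|\le(1+H_0)u+H+1$, Lemma \ref{l-layer} and \eqref{e-deficit}. Thus the integral is at most $C\delta$. Let $\e\to0$ and apply \eqref{e-limit}.
\end{proof}

\section{Stability}\label{s-stab}

Fix $\e$ and $\hat g$ as above, and let $\Phi=(\Phi^1,\Phi^2,\Phi^3):M'\to\R^3$ be as in \eqref{e-BKKS}. Gradients, areas and volumes on $M$ now refer to $\hat g$, except for $D$, $d\sigma$ and $dV$, which keep their meaning. Put
$$
F=|\Phi^*g_E-\hat g|_{\hat g}.
$$
The map $\Phi$ is proper and is a diffeomorphism near infinity, where $F=O(|x|^{-\kappa})$ for some $\kappa>1/2$. On $\p M'$ we have $F\ge1$ by the Neumann condition. Where $F\le1/2$, the map $\Phi$ is a local diffeomorphism with bounded distortion and $|\nabla F|\le C|\nabla^2\Phi|$. By \eqref{e-BKKS},
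\begin{equation}\label{e-F}
\int_{\{F\le1/2\}}|\nabla F|^2\le Cm .
\end{equation}
For $0<s\le1/2$ let $G_s$ be the unbounded component of $\{F<s\}$. The capacity-volume argument in the next proof is due to Dong and Song \cite{DS}. We give it in the form we need.

\begin{lem}\label{l-excision}
There is an open set $G\subset G_{1/4}$ on which $\Phi$ is an embedding, such that $Z=M\setminus G$ is compact, $\p G$ is smooth and transverse to $\Sigma$, and:
\begin{enumerate}
\item[(i)] $|\p G|\le Cm^2$ and $\Vol(G_{3/8}\setminus G)\le Cm^3$;
\item[(ii)] $\|F\|_{L^6(G)}\le Cm^{1/2}$;
\item[(iii)] $|Z\cap\Sigma_t|\le Cm^2$ for every $t\ge-1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $n_s(y)$ be the number of points of $G_s\cap\Phi^{-1}(y)$. It equals $1$ for large $|y|$. The function $V(s)=\int_{\R^3}(n_s-1)\,dy$ is nondecreasing. For a regular value $s$ of $F$, the total variation of $n_s$ is at most $C|\p G_s|$. Since $n_s$ takes integer values, the Sobolev inequality gives
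$$
|V(s)|\le\int_{\R^3}|n_s-1|^{3/2}dy\le C|\p G_s|^{3/2}.
$$
Let $q(s)=\int_{\{F=s\}}|\nabla F|$. By the coarea formula, $V'(s)\ge c\int_{\p G_s}|\nabla F|^{-1}$ for almost every $s$, and $\int_0^{1/2}q\,ds\le Cm$. Thus
$$
|V|^{4/3}\le C|\p G_s|^2\le CqV'\qquad\text{almost everywhere.}
$$
If $V(3/8)>0$, it follows that
$$
3V(3/8)^{-1/3}\ge\int_{3/8}^{1/2}V^{-4/3}V'\,ds\ge c\int_{3/8}^{1/2}\frac{ds}q\ge\frac cm .
$$
So $V(3/8)\le Cm^3$ in any case. The same argument on $(0,1/8]$ gives $V(1/8)\ge-Cm^3$. Hence $\Vol(G_{3/8}\setminus G_{1/8})\le Cm^3$. By \eqref{e-F} and the coarea formula, there is a regular value $s\in(1/8,1/4)$ with $|\p G_s|\le Cm^2$.

Cover the compact immersed surface $\Phi(\p G_s)$ by finitely many small open balls of total boundary area at most $Cm^2$. Take the unbounded component of the complement of their union and round off its corners. This gives a connected open set $O$ with compact complement and smooth boundary, whose closure misses $\Phi(\p G_s)$, and with $|\p O|\le Cm^2$. By the isoperimetric inequality, $\Vol(\R^3\setminus O)\le Cm^3$.

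The function $n_s$ is locally constant off $\Phi(\p G_s)$, so it equals $1$ near the closure of $O$. Hence $\Phi$ maps $G=G_s\cap\Phi^{-1}(O)$ diffeomorphically onto $O$. A small perturbation of $O$ makes $\p G$ transverse to $\Sigma$. We have $|\p G|\le Cm^2$ and
$$
\Vol(G_{3/8}\setminus G)\le C\big(V(3/8)+\Vol(\R^3\setminus O)\big)\le Cm^3 .
$$
This proves (i). Extend $(F\circ\Phi^{-1})^4$ by zero outside $O$ and apply the Sobolev inequality for functions of bounded variation. With norms taken on $G$, this gives
$$
\|F\|_6^4\le C\|F\|_6^3\,\|\nabla F\|_2+C|\p O|\le Cm^{1/2}\|F\|_6^3+Cm^2,
$$
and (ii) follows.

Because the metrics $\gamma_t$ increase, the projection of $\Sigma\times[t,\infty)$ onto $\Sigma_t$ is $1$-Lipschitz for $\tilde g$. A normal trajectory starting in the compact set $Z$ must meet $\p G$. So $Z\cap\Sigma_t$ lies in the projection of $\p G$, which proves (iii).
\end{proof}

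On $\{t\ge0\}$ we have the Euclidean position $x$. We extend it to the collar by setting $x=X_\e$ on each leaf, and we put $P_t=P_0$ for $-1\le t\le0$.

\begin{lem}\label{l-trace}
After composing $\Phi$ with a rigid motion,
$$
\int_{\Sigma_t\cap G}\min\{|\Phi-x|,1\}\,d\sigma\le C\delta\qquad\text{for all }t\in[-1,1].
$$
\end{lem}

\begin{proof}
The domain $E$ is uniformly bi-Lipschitz to a fixed spherical shell. We use two known results, whose constants are uniform over such domains.

{\it Lipschitz truncation} \cite[Proposition A.1]{FJM}: given $\Theta\in W^{1,1}(E,\R^3)$ and $a\ge1$, there is a $Ca$-Lipschitz map $\Psi$ with
$$
\int_{\{\Psi\ne\Theta\}}\big(1+|D\Psi-D\Theta|\big)\,dV\le C\int_{\{|D\Theta|>a\}}|D\Theta|\,dV .
$$

{\it Geometric rigidity} (\cite[Theorem 3.1]{FJM}, and \cite[Section 2.4]{CS} for $p\ne2$): given $\Psi\in W^{1,p}(E,\R^3)$, there is $Q\in SO(3)$ with
$$
\|D\Psi-Q\|_{L^p(E)}\le C\|\dist(D\Psi,SO(3))\|_{L^p(E)} .
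$$

By Lemma \ref{l-excision} (iii), $E\cap Z$ has Euclidean volume at most $Cm^2$. Translate $\Phi$ so that each $\Phi^j$ has median zero on $E\cap G$ with respect to $dV$. Let $T$ truncate each coordinate to $[-L,L]$, where $L=L(\Lambda)$ will be chosen below. Define
$$
\Theta=\min\{1,3-8F\}\;T\circ\Phi\quad\text{on }G_{3/8},\qquad\Theta=0\quad\text{on }M\setminus G_{3/8}.
$$
This map is locally Lipschitz. On $G$ it equals $T\circ\Phi$, so $|\nabla\Theta|\le3$ there. By \eqref{e-F} and Lemma \ref{l-excision} (i),
\begin{equation}\label{e-Theta}
\int_Z|\nabla\Theta|^2\le C_Lm,\qquad\int_Z|\nabla\Theta|\le C_Lm^2 .
\end{equation}

On $E$ we have $|D\Theta|\le2(1+u)|\nabla\Theta|$. Since $(1+u)^2/u=e+4$, Lemma \ref{l-bulk} gives
$$
\int_{E\cap Z}|D\Theta|\,dV\le C\Big(\int_Z|\nabla\Theta|^2\Big)^{\frac12}\Big(\int_{E\cap Z}(e+4)\,dV\Big)^{\frac12}\le C_L\delta^p .
$$
On $E\cap G$, $|D\Theta|\le30$ where $u\le4$, and $|D\Theta|\le Ce$ where $u>4$. Lipschitz truncation with $a=30$ therefore gives a map $\Psi$, whose Lipschitz constant is bounded independently of $L$, with
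\begin{equation}\label{e-Psi}
\int_{\{\Psi\ne\Theta\}}\big(1+|D\Psi-D\Theta|\big)\,dV\le C_L\delta^p .
\end{equation}
If $m$ is small in terms of $L$, the choice of medians shows that each $\Psi^j$ vanishes somewhere. Hence $|\Psi|\le C_1$, with $C_1$ independent of $L$. We now fix $L=C_1+10$. Then $\Psi=\Phi$ on $G\cap\{\Psi=\Theta\}$.

Let $E'=E\cap G\cap\{\Psi=\Theta\}\cap\{\frac12\le u\le2\}$. By \eqref{e-Psi} and Lemma \ref{l-bulk}, $E\setminus E'$ has Euclidean volume at most $C\delta^p$. The map $\Phi$ preserves orientation near infinity, hence on the connected set $G$. So almost everywhere on $E'$,
$$
\dist(D\Psi,SO(3))\le C|\Phi^*g_E-g_E|\le C\big(F+m+|u-1|\big).
$$
By Lemmas \ref{l-bulk} and \ref{l-excision} (ii), $\|\dist(D\Psi,SO(3))\|_{L^p(E)}\le C\delta$. Let $Q$ be given by geometric rigidity, and let $b$ be the mean of $\Psi-Qx$ on $E$. By \eqref{e-Psi}, the boundedness of $\Theta$ and $\Psi$, and the Poincar\'e inequality, the map $Y=\Theta-Qx-b$ satisfies
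$$
\|Y\|_{W^{1,1}(E)}\le C\delta .
$$
Integration along rays from the origin gives $\int_{\Sigma_t}|Y|\,d\sigma\le C\delta$ for $\eta\le t\le1$.

For $-1\le t<\eta$ we integrate along the normal trajectories instead. Along them $x$ moves by at most $\eta$, and $d\sigma$ increases. Hence
$$
\int_{\Sigma_t}|Y|\,d\sigma\le\int_{\Sigma_\eta}|Y|\,d\sigma+C\eta+C\int_{\Sigma\times[-1,\eta]}|\nabla\Theta| .
$$
The volume of $\Sigma\times[-1,\eta]$ is at most $C\delta$, by Lemma \ref{l-layer} and the choice of $\e$. With \eqref{e-Theta}, the right side is at most $C\delta$.

Finally, $|Qx+b|\le C_1+8$ on $B_4$. So $|Y|\ge1$ at any point of $G\cap\{-1\le t\le1\}$ where $T\circ\Phi\ne\Phi$. Thus $\min\{|\Phi-Qx-b|,1\}\le|Y|$ on all of this set, and the lemma follows.
\end{proof}

Let $U_t$ be the image under $\Phi$ of the part of $G$ enclosed by $\Sigma_t$.

\begin{lem}\label{l-volume}
For all $t\in[-1,1]$ we have $\Vol(U_t\,\triangle\,P_t)\le C\delta$.
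\end{lem}

\begin{proof}
The set $U_t$ is bounded, and its boundary lies in $\Phi(\Sigma_t\cap G)\cup\Phi(\p G)$. By Lemmas \ref{l-excision} and \ref{l-trace},
\begin{equation}\label{e-perimeter}
\int_{\p U_t}\min\{\dist(y,\p P_t),1\}\le C\delta .
\end{equation}
Write $y=r\xi$ with $\xi\in\p P_t$, and let $\chi$ be the characteristic function of $U_t$. The part of $\p U_t$ in $\{r\le1/2\}\cup\{r\ge2\}$ has area at most $C\delta$. We apply the relative isoperimetric and trace inequalities on each of these two regions. They show that $\chi$ differs from a constant $0$ or $1$ by at most $C\delta$ in $L^1$, both on the region and on its boundary. For the unbounded region the constant is $0$.

On almost every ray, $\int_{1/2}^1|\chi(r\xi)-\chi(\xi/2)|\,dr$ is at most the sum of $1-r$ over the jumps of $\chi$ in $[1/2,1)$. The analogous bound holds on $(1,2]$, with $\chi(2\xi)$ in place of $\chi(\xi/2)$. We integrate over $\xi$ and use \eqref{e-perimeter}. It follows that for each $t$,
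$$
\text{either}\quad\Vol(U_t)\le C\delta\quad\text{or}\quad\Vol(U_t\,\triangle\,P_t)\le C\delta .
$$
Now $\Vol(P_t)\ge c$ and $\Vol(U_t)$ is continuous in $t$. So for small $m$ the same alternative holds for all $t$. By Lemmas \ref{l-bulk} and \ref{l-excision} (iii), $E\cap G\cap\{u\ge\frac12\}$ has volume at least $c$. Hence $\Vol(U_1)\ge c$, which excludes the first alternative.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main} (i)--(iii)]
Take the region $Z\cap\Omega$ and the restriction of $\Phi$ to $G\cap\Omega$. On $\Omega$ we have $|\hat g-g|_g\le Cm$. Assertion (i) follows from Lemma \ref{l-excision} (i) and (iii). Assertion (iii) follows from Lemmas \ref{l-trace} and \ref{l-volume} with $t=-1$, together with \eqref{e-eps}. In particular $G\cap\Omega$ has volume at most $C$. Then (ii) follows from Lemma \ref{l-excision} (ii) and the fact that $F<1/4$ on $G$.
\end{proof}

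To control distances we remove a little more, as was done for the ADM mass in \cite{DS}.

\begin{proof}[Proof of Theorem \ref{t-conv}]
After a fixed translation and scaling, Theorem \ref{t-main} applies for large $i$ with one $\Lambda$ and with $m_i\to0$. Fix a small $r>0$. In this proof $C$ may depend on $P$, and $o(1)$ refers to $i\to\infty$.

By \eqref{e-F}, Lemma \ref{l-excision} (ii) and the coarea formula, there is a regular level of $F$ between $r/2$ and $r$ whose area in $G$ is $o(1)$. Remove also the part of $\Omega_i$ above this level, which has volume $o(1)$. Let $U_i\subset\R^3$ be the image under $\Phi_i$ of what is left. On $U_i$, the metric $g_i$ agrees with $g_E$ up to a factor $1+Cr$.

Choose a convex body $P'$ in the interior of $P$, at Hausdorff distance at most $r^2$ from $P$. By Theorem \ref{t-main},
$$
\Vol(U_i\,\triangle\,P)=o(1),\qquad|\p U_i\cap P'|=o(1).
$$
For a fixed vector $v$, the points $y$ for which the segment $[y,y+v]$ meets $\p U_i\cap P'$ form a set of volume at most $|v|\,|\p U_i\cap P'|$. Hence $[y,y']\subset U_i$ for all pairs $(y,y')\in P'\times P'$ outside a set of measure $o(1)$.

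Fix finitely many small balls in $P'$ such that any choice of one point $y_j$ from each ball is $r^2$-dense in $P'$. By Fubini's theorem, for large $i$ we can make this choice with two properties. All segments $[y_j,y_k]$ lie in $U_i$, and so do all segments $[y_j,y]$ for $y\in P'$ outside a set of volume $o(1)$. Let $\Gamma$ be the union of the segments $[y_j,y_k]$ of length at most $2r$. Any two vertices $y_j,y_k$ are joined in $\Gamma$ by a path of length at most $|y_j-y_k|+Cr$. To see this, divide $[y_j,y_k]$ into at most $C/r$ pieces of length at most $r$, and move each division point to a nearest vertex.

Let $\rho$ be the distance from $\Gamma$ in the Euclidean length metric of $U_i$. The set $\{\rho>r\}$ has volume at most $Cr^2+o(1)$. Apply the coarea formula to a smooth approximation of $\min\{\rho,3r\}$. For large $i$ this gives a piecewise smooth region between $\{\rho\le r\}$ and $\{\rho<3r\}$ whose relative boundary has area at most $Cr$. Choose a finite subset of this region which is $r$-dense in its own length metric. Join each chosen point to $\Gamma$ by a curve in $U_i$ of length less than $3r$, and add thin tubes of negligible area around these curves. Call the closure of the result $W_i$.

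Every point of $W_i$ is joined to a vertex of $\Gamma$ by a path in $W_i$ of length at most $Cr$. So the length metric $d_i$ induced by $g_i$ on $W_i$ satisfies
$$
\big|d_i(y,y')-|y-y'|\big|\le Cr .
$$
Also $W_i$ is within Hausdorff distance $Cr$ of $P$, and its volume measure is within $Cr$ of that of $P$ in total variation. The total boundary area of the part removed from $\Omega_i$ is at most $Cr$. Letting $r=r_i\to0$ slowly, we obtain measured Gromov-Hausdorff convergence.

For the intrinsic flat distance \cite{SW}, embed $P$ and all $(W_i,d_i)$ isometrically in a compact subset of $\ell^\infty$. We do this so that the distance between $y\in W_i$ and its Euclidean nearest point in $P$ tends to zero uniformly. The currents of the $W_i$ have bounded masses and boundary masses. By \cite{AK,Wen}, any subsequence has a further subsequence converging in the flat distance to an integral current $\mathcal T$ supported in $P$. Extend the inclusion $P\to\R^3$ to a Lipschitz map $\pi$ on $\ell^\infty$. The maps $\pi|_{W_i}$ and the inclusions $W_i\to\R^3$ are uniformly Lipschitz, and their difference tends to zero uniformly. Hence $\pi_\#\mathcal T$ is the limit of the Euclidean currents of the $W_i$, which is the current of $P$. Since $\pi$ is the identity on $P$, $\mathcal T$ is the current of $P$.
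\end{proof}

\section{Sharpness}\label{s-sharp}

\begin{lem}\label{l-sharp}
Theorem \ref{t-main} (iv) fails for every $\a>1/3$. In the uniformly convex case it fails for every $\a>1/2$.
\end{lem}

\begin{proof}
We use surfaces of revolution about the $x_3$-axis, symmetric in the plane $x_3=0$. Let $\ell\in[0,4]$ be arclength along the profile from the north pole. Let $\rho$ be the distance to the axis, and write $\rho'=\cos\theta$. Choose a smooth nondecreasing function $\vartheta$ with $\vartheta=0$ on $[0,1]$ and $\vartheta(4-\ell)=\pi-\vartheta(\ell)$. For small $b>0$, let $\Omega$ be the convex body with
$$
\theta(\ell)=b\ell+(1-4b/\pi)\,\vartheta(\ell).
$$
Its principal curvatures are at least $cb$, and they equal $b$ on the cap $\{\ell\le1\}$. Here all constants are independent of $b$. Give $\Omega$ the scalar flat metric
$$
g_s=w^4g_E,\qquad w=1+s(x_1^2+x_2^2-2x_3^2),\qquad|s|\le s_0b^2 .
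$$
Both $K$ and $H$ change by $O(s)$, so they stay positive if $s_0$ is a small constant. The Weyl embedding of the boundary is the surface of revolution with radius $w^2\rho$, arclength $w^2d\ell$, and angle $\theta_s$ given by
$$
\cos\theta_s=\cos\theta+2\rho w'/w .
$$
On $[0,2]$ we have $|\rho w'|\le C|s|\ell^2$ and $b\ell\le\theta\le\pi/2$. Hence $|\theta_s-\theta|\le C|s|/b$. After a fixed scaling, all these examples satisfy the hypotheses of Theorem \ref{t-main} with the same $\Lambda$.

The two total mean curvatures are
\begin{align*}
\int H_0\,d\sigma&=2\pi\int_0^4(\sin\theta_s-\theta_s\cos\theta_s)\,w^2d\ell,\\
\int H\,d\sigma&=\int_{\p\Omega}\big(H_{g_E}w^2+4w\,\p_\nu w\big)\,d\sigma_{g_E}.
\end{align*}
The derivative of $\sin\theta-\theta\cos\theta$ with respect to $\cos\theta$ is $-\theta$. So the Brown-York mass $\mu(s)$ satisfies $|\mu'(s)-\mu'(0)|\le C|s|/b$. We have $\mu(0)=0$, and $\mu\ge0$ by Theorem \ref{t-ST}. Therefore $\mu'(0)=0$ and
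$$
\mu(s)\le Cs^2/b .
$$

Let $s>0$. On the cap, $w'=2s\rho(1+O(b))$ and $\Delta\log w=4s+O(sb)$. It follows that the new Gaussian curvature and the square of the principal curvature $\sin\theta_s/(w^2\rho)$ are both equal to $b^2-8s+O(sb)$. Thus, on the cap,
$$
H_0=2\sqrt{b^2-8s}+O(s),\qquad H=2b+O(s).
$$
For a fixed bump function $\varphi\ge0$ supported near the north pole and for small $b$, we get
$$
\int(H-H_0)\,\varphi\circ X\,d\sigma\ge cs/b .
$$

Take $s=s_0b^2$ and let $b\to0$. The last integral is at least $cb$, while the mass is at most $Cb^3$. This proves the first statement. For the second, fix $b$ and let $s\to0$.
\end{proof}

\begin{rem}
The power in Theorem \ref{t-main} (i) is also optimal. Start at the sphere of area $4\pi$ in the Schwarzschild manifold of small mass $\mu$ and continue inward through the neck. Close up with a round cap of very large volume, keeping rotational symmetry and $R\ge0$. The Brown-York mass is $1-\sqrt{1-2\mu}\le2\mu$. If $Z$ is as in the theorem, then $\Omega\setminus Z$ has bounded volume and contains most of $\Sigma$. So at least half of the radial geodesics meet both $Z$ and its complement. Every orbit has area at least $16\pi\mu^2$, hence $|\p Z|\ge8\pi\mu^2$.
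\end{rem}

\end{document}
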